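\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bII}{\mathbf{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
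\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[A bending theory for elastoplastic plates with creases]{Derivation of a bending theory for thin\\ 3D elastoplastic plates with creases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the $\Gamma$-limit of three-dimensional finite-strain elastoplasticity for a thin plate in the bending regime. The yield stress and the hardening modulus are both of the order of the thickness, and their ratio satisfies a universal bound, which cannot be dropped. The limit is a perfectly plastic Kirchhoff theory, defined on all isometric immersions whose gradient has bounded variation. The plate may develop straight or curved creases, whose position is not prescribed and whose cost is proportional to the folding angle. The lower bound rests on an explicit calibration on the sphere of normals. The upper bound is constructed for every admissible limit, although smooth isometries are not dense.
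\end{abstract}

\maketitle

\section{Introduction}

The geometric rigidity estimate of {\sc Friesecke, James}, and {\sc M\"uller} \cite{FJM} made it possible to obtain the classical theories of thin bodies from nonlinear elasticity. In the bending regime, where rotations are large and strains are of the order of the thickness, it leads to Kirchhoff's theories of plates \cite{FJM} and rods \cite{MoraMuller}. The admissible deformations of the plate are the $W^{2,2}$ isometric immersions. They are $C^1$ and developable \cite{Pakzad}, so the theory contains no folds and cannot describe a sheet packed into a small ball.

Real sheets fold because they are not perfectly elastic. For cracks and voids, bending theories with discontinuities were obtained by {\sc Schmidt} \cite{Schmidt}, by {\sc Santilli} and {\sc Schmidt} \cite{SS}, and by {\sc Friedrich, Kreutz}, and {\sc Zemas} for rods \cite{FKZrods} and plates \cite{FKZplates}. In these models a fold comes from a crack or a collapsed void, and it costs as much as a complete cut, whatever its angle. Folding along a prescribed weakened arc is treated in \cite{BBH}. The usual cause of a crease in a metal sheet, however, is plastic flow, which is listed in \cite{FKZrods} beside cracks and voids among the effects that dimension reduction has yet to account for fully. This article derives a plate theory with free creases from plasticity.

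We first recall what is known for thin plastic bodies. Perfectly plastic plates have been derived from \emph{linearized} three-dimensional models, both in the static case \cite{Percivale, Temam} and for evolutions \cite{DavoliMora, MaggianiMora}; see \cite{LieroMielke} for the case with hardening. Their deflections have bounded Hessian \cite{Demengel}, and they can form hinges of infinitesimal angle. Starting from \emph{finite} plasticity, {\sc Davoli} \cite{Davoli1, Davoli2} obtained plate theories in the von K\'arm\'an regime and below, and {\sc Neukamm} and {\sc Richter} \cite{NR} treated rods in the bending regime. As in the linearization result \cite{MS}, the hardening in these works is as strong as the elastic response. It survives in the limit and excludes hinges. To our knowledge, no derivation from finite plasticity has covered large bending of plates, or hinges of finite angle.

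We consider a plate $\Omega_h=S\times(-\frac h2,\frac h2)$, a deformation $v$, and a plastic strain $P$ with values in $SL(3)$. The energy is
\begin{equation}\label{eq:F}
\mathcal F^h(v,P):=\int_{\Omega_h}W(\nabla v\,P^{-1})+h\,\D(P)\dd x\,.
\end{equation}
Here $W$ is the elastic energy density, and $\D$ is the sum of a von Mises dissipation distance \cite{Mielke} and a hardening energy. Minimizing \eqref{eq:F} is the incremental problem of finite plasticity, started from the virgin state.

Curvatures of order one produce strains of order $h$. A yield stress much larger than $h$ would not be reached by such strains, and a much smaller one would make elasticity negligible. This explains the factor $h$ in \eqref{eq:F}. The same factor multiplies the hardening energy. Thus the hardening modulus is comparable to the yield stress and small compared with the elastic moduli, as is typical for metals.

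Our main result, Theorem \ref{thm:main}, states that $h^{-3}\mathcal F^h$ $\Gamma$-converges to
\begin{equation}\label{eq:intro}
\int_S\Psi(\II)\dd x'+\frac{\sqrt2}{4}\,|\II^c|(S)+\frac{\sqrt2}{4}\int_{J_{\nabla y}}\theta\dd\H^1 .
\end{equation}
The limit is defined on isometric immersions $y\colon S\to\R^3$ with $\nabla y\in BV$. The fields $\II$ and $\II^c$ are the absolutely continuous and Cantor parts of the second fundamental form, $J_{\nabla y}$ is the set of creases, and $\theta\in(0,\pi]$ is the folding angle. The density $\Psi$ is Kirchhoff's quadratic form for small curvatures and grows linearly for large ones. On piecewise affine isometries, \eqref{eq:intro} is the fully plastic moment times the sum of length times angle over all creases. This is the formula of yield-line theory \cite{Johansen}, here at finite rotations. The class also contains cones, curved creases, and infinite cascades of folds. As an application, the energy needed to crumple a plastic sheet into a ball is of bending order and is described by a two-dimensional minimum problem (Corollary \ref{cor:confinement}).

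Let us be precise about the scope. We assume that the hardening modulus is at least a universal multiple of the yield stress. Example \ref{ex:threshold} shows that the theorem is false without such a condition. The result is static, like those in \cite{FKZrods, FKZplates}. We do not treat evolutions, and we include neither cracks nor a global injectivity constraint.

\subsection{Organization of the paper and proof strategy}
Section \ref{sec:model} contains the model and the results. In Section \ref{sec:prep} we average a deformation on the scale $h$. The plastic strain is controlled to leading order only in $L^1$, where geometric rigidity fails \cite{CFM}. We therefore use rigidity in $L^2$ only for the quadratic errors. They have the same order as the energy, and they are absorbed by the hardening. Compactness follows in Section \ref{compactness}.

The lower bound is proved in Section \ref{liminf}. Away from the creases we use convex duality and a truncation in the spirit of \cite{FonsecaMuller}. On a crease of finite angle convexity is not enough. In von Mises plasticity a saddle can be cheaper than a cylinder with the same largest curvature, so slicing across the crease gives the wrong constant. We use instead a calibration, in the manner of the entropies of \cite{JinKohn, DKMO}. It is built from one explicit vector field on the sphere, see Subsection \ref{sec:calibration}, and it is exact for all angles up to $\pi$.

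Section \ref{limsup} contains the upper bound. The limits cannot in general be approximated by smooth isometries. We mollify on a scale $Mh$ and correct the profile along the creases, following an idea used for the Aviles--Giga functional in \cite{CDL, Poliakovsky}. The stretching is estimated by a commutator as in \cite{CDLS}. The resulting surface may degenerate near the vertices, where plastic incompressibility would make the energy too large. There we replace it by a branched immersion, using the theorem of Smale and Hirsch. Finally, we thicken the surface in a volume-preserving way, as in \cite{ContiDolzmann}.

\subsection{Notation}
We write $x=(x',x_3)$ and $I:=(-\frac12,\frac12)$. For $R\in\R^{3\times3}$, $R'$ is the matrix formed by the first two columns. We use the Frobenius norm, $\dev$ denotes the trace-free part, and $\R^{3\times3}_{\dev}$ is the space of symmetric trace-free matrices. We set $\epsilon_{12}=-\epsilon_{21}=1$ and $\epsilon_{11}=\epsilon_{22}=0$. For a function $f$ on $S\times I$ we put $\bar f:=\int_If\dd x_3$. We fix a radial mollifier $\eta\ge0$ supported in the unit disc of $\R^2$. Convolution with $\eta_h:=h^{-2}\eta(\cdot/h)$ acts on $x'$ only.

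For $BV$ functions we follow \cite{AFP}. In particular, $S_u$ and $J_u$ are the approximate discontinuity set and the jump set, and $\tilde Du$ and $D^ju$ are the diffuse and the jump part of $Du$. Outside $S_u$ we use the precise representative.

The symbol $C_*$ denotes \emph{universal} constants, which depend on no data of the problem. The constants $c$ and $C$ may depend on the data, but not on $h$.

\section{The model and the main results}\label{sec:model}

\textbf{Model in the reference domain:} Let $S\subset\R^2$ be a bounded Lipschitz domain. We assume that the Borel function $W\colon\R^{3\times3}\to[0,\infty]$ satisfies
\begin{equation}\label{eq:W}
\begin{aligned}
&\text{(i) } W(RF)=W(F)\text{ for all }R\in SO(3),\ F\in\R^{3\times3},\\
&\text{(ii) } W(\Id)=0\text{, and $W$ is $C^2$ near }SO(3),\\
&\text{(iii) } W(F)\ge c\dist^2(F,SO(3))+c\dist^4(F,SO(3)).
\end{aligned}
\end{equation}
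No upper bound is imposed, so $W$ may be infinite for $\det F\le0$. For some $K\ge1$, the Borel function $\D\colon SL(3)\to[0,\infty]$ is assumed to satisfy
\begin{equation}\label{eq:D}
\begin{aligned}
&\text{(i) } \D(P)\ge|\dev\sym(P-\Id)|+K|P-\Id|^2+c|P-\Id|^4,\\
&\text{(ii) } \D(\exp p)\le|p|+C_r|p|^2\text{ for all $r>0$ and }p\in\R^{3\times3}_{\dev},\ |p|\le r.
\end{aligned}
\end{equation}
So $\D$ is the von Mises dissipation to first order, and $K$ measures the ratio of hardening modulus to yield stress. The standard choice of $\D$ is discussed in Example \ref{ex:threshold}.

\textbf{Rescaling of the model:} Let $\Omega:=S\times I$ and $\nabla_hy:=(\nabla'y\,|\,h^{-1}\partial_3y)$. For $y\in W^{1,2}(\Omega;\R^3)$ and measurable $P\colon\Omega\to SL(3)$, the energy $h^{-3}\mathcal F^h$ becomes
\[
\E^h(y,P):=\int_\Omega\frac1{h^2}W(\nabla_hy\,P^{-1})+\frac1h\D(P)\dd x\,.
\]

\textbf{Limiting model:} The admissible limits form the set
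\[
\mathcal A:=\big\{y\in W^{1,\infty}(S;\R^3):\ \nabla y^T\nabla y=\Id_2\text{ a.e.},\ \nabla y\in BV(S;\R^{3\times2})\big\}.
\]
We regard them also as maps on $\Omega$ that do not depend on $x_3$. For $y\in\mathcal A$ let $\nu:=\partial_1y\wedge\partial_2y$ and $R:=(\nabla y\,|\,\nu)\in BV(S;SO(3))$. The diffuse second fundamental form is the measure
\[
\bII:=\nabla y^T\tilde D\nu=\II\,\L^2+\II^c .
\]
By the chain rule, $\partial_ky\cdot\tilde D_j\partial_iy$ is antisymmetric in $(i,k)$. It is also symmetric in $(i,j)$, and hence zero. Therefore
\begin{equation}\label{eq:gauss}
\tilde D_j\partial_iy=-\nu\,\bII_{ij},
\end{equation}
and $\bII$ is symmetric. On $J:=J_{\nabla y}=J_R$, with normal $n$ and tangent $t$, we have $\partial_ty^+=\partial_ty^-$ because $y$ is continuous. The folding angle is $\theta:=\arccos(\nu^+\cdot\nu^-)\in(0,\pi]$.

Let $\Q_3(G):=D^2W(\Id)[G,G]$. For $A\in\R^{2\times2}_{\rm sym}$ we set
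\[
\iota(A):=\begin{pmatrix}A&0\\0&-\tr A\end{pmatrix},\qquad
\Q_2(A):=\min_{z\in\R^3}\Q_3(\iota(A)+z\otimes e_3),
\]
and $H(A):=|\iota(A)|=(|A|^2+(\tr A)^2)^{1/2}$. For nonsymmetric $A$ we put $H(A):=H(\sym A)$. The reduced densities are
\[
\Psi_2(A):=\min_{B\in\R^{2\times2}_{\rm sym}}\Big\{\tfrac12\Q_2(B)+H(A-B)\Big\},\qquad\Psi(A):=\int_I\Psi_2(x_3A)\dd x_3\,.
\]
The function $\Psi_2$ is convex, even, and $C^1$. Its conjugate $\Psi_2^*$ equals the conjugate of $\frac12\Q_2$ on the plane-stress yield set
\[
\K:=\{\sigma\in\R^{2\times2}_{\rm sym}:\ \sigma:A\le H(A)\text{ for all }A\},
\]
and it is infinite elsewhere. Note that $|\sigma|\le\sqrt3$ on $\K$. For $y\in\mathcal A$ we define
\begin{equation}\label{eq:E0}
\E^0(y):=\int_S\Psi(\II)\dd x'+\frac{\sqrt2}4|\II^c|(S)+\frac{\sqrt2}4\int_J\theta\dd\H^1 .
\end{equation}
By \eqref{eq:gauss} and Alberti's theorem \cite{Alberti}, the polar of $\II^c$ has rank one. Hence
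\begin{equation}\label{eq:rankone}
H(\II^c)=\sqrt2\,|\II^c|\quad\text{as measures.}
\end{equation}

\textbf{Main results:} All limits $h\to0$ are taken along an arbitrary sequence.

\begin{theorem}[Compactness]\label{thm:comp}
Suppose that $\sup_h\E^h(y_h,P_h)<\infty$ and that the means of $y_h$ are bounded. Then there is $y\in\mathcal A$ such that, along a subsequence,
\begin{equation}\label{eq:conv}
y_h\to y\ \text{ in }W^{1,2}(\Omega),\qquad\nabla_hy_h\to R\ \text{ in }L^2(\Omega),\qquad P_h\to\Id\ \text{ in }L^4(\Omega).
\end{equation}
\end{theorem}

\begin{definition}
We write $(y_h,P_h)\overset{\tau}{\to}y$ if \eqref{eq:conv} holds.
\end{definition}

\begin{theorem}[$\Gamma$-convergence]\label{thm:main}
There is a universal constant $K_0$ such that the following holds if \eqref{eq:W} and \eqref{eq:D} are satisfied with $K\ge K_0$.

{\rm(i) ($\Gamma$-liminf inequality)} If $y\in\mathcal A$ and $(y_h,P_h)\overset{\tau}{\to}y$, then
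\[
\E^0(y)\le\liminf_{h\to0}\E^h(y_h,P_h).
\]

{\rm(ii) ($\Gamma$-limsup inequality)} For every $y\in\mathcal A$ there are $(y_h,P_h)\overset{\tau}{\to}y$ with
\[
\limsup_{h\to0}\E^h(y_h,P_h)\le\E^0(y).
\]
The maps $y_h$ can be chosen Lipschitz, uniformly convergent, and with $\det\nabla_hy_h>0$ a.e.
\end{theorem}

\begin{corollary}[Crumpling of plastic sheets]\label{cor:confinement}
Let $K\ge K_0$. For $r>0$, the functional $\E^0$ has a minimum $\mathfrak m(r)$ on $\{y\in\mathcal A:\|y\|_\infty\le r\}$, and $c/r\le\mathfrak m(r)\le C/r$ for small $r$. For all but countably many $r$,
\[
\lim_{h\to0}\ \inf\{\E^h(y,P):\|y\|_\infty\le r\}=\mathfrak m(r).
\]
\end{corollary}

\begin{remark}[Discussion on the limiting model]
For small $r$, no $W^{2,2}$ isometry maps $S$ into a ball of radius $r$ \cite{Pakzad}. The elastic confinement problem \cite{ContiMaggi} thus has no limit at the bending scale, whereas the plastic one does. The same observation shows that $\mathcal A$ is not contained in the uniform closure of the $W^{2,2}$ isometries. In particular, \eqref{eq:E0} cannot be obtained by first letting $h\to0$ with strong hardening and then removing the hardening. The constant $K$ does not appear in \eqref{eq:E0}, because an optimal crease is spread over a width that is much larger than $h$ and still tends to zero.
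\end{remark}

\begin{example}[The dissipation distance and the role of $K_0$]\label{ex:threshold}
Let $\mathsf d(P)$ be the infimum of $\int_0^1|\dot\gamma\gamma^{-1}|\dd s$ over all paths $\gamma$ in $SL(3)$ from $\Id$ to $P$, and let
\[
\D(P):=\mathsf d(P)+k\big(|P-\Id|^2+|P-\Id|^4\big).
\]
Since $\mathsf d(\exp p)\le|p|$, condition \eqref{eq:D}(ii) holds. If $\mathsf d(P)\le|P-\Id|\le1$, Gronwall's lemma gives $|P-\Id|\le\mathsf d(P)+C_*\mathsf d(P)^2$. Hence $\mathsf d(P)\ge|P-\Id|-C_*|P-\Id|^2$ for all $P$, and Theorem \ref{thm:main} applies when $k\ge K_0+C_*$.

For small $k$ the $\Gamma$-liminf inequality fails, because a thin slip band is cheaper than a smooth hinge. Use the coordinates $s=(x_1/h,x_3)$ in $\R\times I$, and polar coordinates $(r,\phi)$ about $(-1,0)$. Let $\chi$ increase affinely from $0$ to $1$ on $[1,1+\delta]$ and be constant on either side. Let $T$ be the identity for $s_1\le-1$, and $T(r,\phi):=(r,\phi+\theta\chi(r))$ for $s_1>-1$. The maps $y_h:=(hT_1(s),x_2,hT_2(s))$ converge to a straight fold of angle $\theta$. Their rescaled gradient is a rotation times a simple shear $P_h$ of amount $r\theta\chi'(r)$, so the elastic energy vanishes. By polar decomposition, $\mathsf d(P)\le C(1+\log|P|)$. The energy per unit length is therefore at most $C\delta(1+|\log\delta|)+Ck\delta^{-3}$. This is less than $\frac{\sqrt2}4\theta$ if first $\delta$ and then $k$ are chosen small.
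\end{example}

\section{Smooth approximation of deformations}\label{sec:prep}

In Sections \ref{sec:prep}--\ref{liminf}, $(y_h,P_h)$ is a sequence with bounded energy and $h$ is small. We write $F:=\nabla_hy_h$ and $P:=P_h$, and we denote the integrand of $\E^h(y_h,P_h)$ by $\mathsf e_h$. We also set
\[
\mathsf e_h^0:=\mathsf e_h-\frac Kh|P-\Id|^2\ge0,\qquad q_h:=|P-\Id|^2+h^{5/4}\mathsf e_h\le Ch\,\mathsf e_h\,.
\]

\subsection{Pointwise estimates}

\begin{lemma}\label{lem:point}
Almost everywhere in $\Omega$, and for all $R\in SO(3)$ and $\sigma\in\K$,
\begin{align*}
&{\rm(i)}\quad\dist^2(F,SO(3))\le3q_h\,,\\
&{\rm(ii)}\quad|\sym(R^TF)-\Id|\le Ch(1+\mathsf e_h)+C|F-R|^2,\\
&{\rm(iii)}\quad\tfrac1h\,\sigma:(R'^T\nabla'y_h-\Id_2)\le\mathsf e_h^0+\Psi_2^*(\sigma)+\tfrac{C_*}h\big(|F-R|^2+q_h\big)+o(1),
\end{align*}
where $o(1)$ depends only on $h$ and $W$.
\end{lemma}

\begin{proof}
Let $O\in SO(3)$ be nearest to $FP^{-1}$, and write $FP^{-1}=O(\Id+G)$. Then $|G|=\dist(\Id+G,SO(3))$ and
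\[
O^TF-\Id=G+(P-\Id)+G(P-\Id).
\]
By \eqref{eq:W} and \eqref{eq:D}, we have $|G|^2+|G|^4\le Ch^2\mathsf e_h$ and $|P-\Id|^4\le Ch\,\mathsf e_h$. Hence
\[
|G|^2|P-\Id|^2\le h^{-1/2}|G|^4+h^{1/2}|P-\Id|^4\le Ch^{3/2}\mathsf e_h\,.
\]
For small $h$ this gives $|F-O|^2\le3q_h$, and thus (i).

Let $Z:=R^TO-\Id$. Then $\sym Z=-\frac12Z^TZ$ and $|Z|\le|F-R|+|F-O|$. Since $\det P=1$, we have $|\tr(P-\Id)|\le C_*|P-\Id|^2$. Expanding $R^TF=(\Id+Z)O^TF$ and setting $p:=\dev\sym(P-\Id)$, we obtain
\[
|\sym(R^TF)-\Id-\sym G-p|\le C_*\big(|F-R|^2+q_h\big).
\]
This implies (ii), because $|G|\le h+|G|^2/h$ and $|p|\le h\,\mathsf e_h$.

For (iii), extend $\sigma$ by zero to a $3\times3$ matrix. The definition of $\K$ gives $\sigma:p\le|p|$. It remains to check that
\[
h^{-1}\sigma:G-h^{-2}W(\Id+G)\le\Psi_2^*(\sigma)+o(1).
\]
If $|G|\ge Ch$, the left side is negative by coercivity. Otherwise a Taylor expansion bounds it by $\sup_{G'}\{\sigma:G'-\frac12\Q_3(G')\}+o(1)=\Psi_2^*(\sigma)+o(1)$.
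\end{proof}

\subsection{Rigidity results and averages}
We use two classical inequalities on a fixed cylinder $U\subset\R^3$. By \cite[Theorem 3.1]{FJM}, for $v\in W^{1,2}(U;\R^3)$ there is $R\in SO(3)$ with
\[
\|\nabla v-R\|_{L^2}\le C_*\|\dist(\nabla v,SO(3))\|_{L^2}.
\]
By the Korn--Poincar\'e inequality \cite[Chapter II]{Temam}, for $u\in W^{1,1}(U;\R^3)$ there are a skew matrix $A$ and $z\in\R^3$ with
\[
\|u-Ax-z\|_{L^1}\le C_*\|\sym\nabla u\|_{L^1}.
\]

Let $S_h:=\{x'\in S:\dist(x',\partial S)>2h\}$. For $x'\in S_h$ let $U(x'):=B_{2h}(x')\times I$ and
\[
\eps(x')^2:=\fint_{U(x')}q_h\,,\qquad a(x'):=\fint_{U(x')}(1+\mathsf e_h).
\]
Then $\eps^2\le Cha$ and $\int_{S_h}a\le C$. For a bounded \emph{odd} function $\varsigma\colon I\to\R$ we define the smooth fields
\[
m:=\eta_h*\bar y_h,\qquad b_\varsigma:=\frac1h\,\eta_h*\int_I\varsigma\,y_h\dd x_3\,,
\]
and the number $\langle\varsigma\rangle:=\int_Ix_3\varsigma\dd x_3$. For $\varsigma=4\sgn$ we have $\langle\varsigma\rangle=1$, and we write $b$ for $b_\varsigma$. The matrix field $Q_h:=(\nabla m\,|\,b)$ will serve as an approximate frame.

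\begin{proposition}\label{prop:avg}
For every $x'\in S_h$ there is $R_{x'}=(r_1|r_2|r_3)\in SO(3)$ with the following properties, where $\eps$ and $a$ are evaluated at $x'$.

{\rm(i)} $\fint_{U(x')}|F-R_{x'}|^2\le C_*\eps^2$.

{\rm(ii)} For all odd $\varsigma$ with $|\varsigma|\le4$, on $B_h(x')$,
\[
|\nabla m-R_{x'}'|+h|\nabla^2m|+|b_\varsigma-\langle\varsigma\rangle r_3|+h|\nabla b_\varsigma|\le\min\{C_*\eps,\,Cha\}.
\]

{\rm(iii)} For all odd measurable $\sigma\colon I\to\K$, at the point $x'$,
\[
\sum_{i,j=1}^2r_i\cdot\partial_jb_{\sigma_{ij}}\le\eta_h*\bar{\mathsf e}_h^0+\int_I\Psi_2^*(\sigma)\dd x_3+C_*\frac{\eps^2}h+o(1).
\]
\end{proposition}

\begin{proof}
In the unscaled variable $\hat z=(z',hz_3)$, the set $U(x')$ is a translated and dilated copy of a fixed cylinder. Rigidity and Lemma \ref{lem:point}(i) give a rotation $R$ satisfying (i). By Lemma \ref{lem:point}(ii), $\fint_{U(x')}|\sym(R^TF)-\Id|\le Cha$.

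Apply the Korn--Poincar\'e inequality to $R^Ty_h-\hat z$. Comparison with the Poincar\'e inequality shows that the resulting skew matrix satisfies $|A|\le C_*\eps$. Set $R_{x'}:=R\exp A$. Then (i) still holds, and $|R_{x'}-R-RA|\le C_*\eps^2\le Cha$. For a suitable constant $z_0$, the function $u:=y_h-R_{x'}\hat z-z_0$ therefore satisfies
\[
\fint_{U(x')}|u|\le h\min\{C_*\eps,Cha\}.
\]
Here the first bound comes from (i) and the Poincar\'e inequality. Since $\varsigma$ is odd,
\[
\nabla m-R_{x'}'=\nabla\eta_h*\bar u,\qquad b_\varsigma-\langle\varsigma\rangle r_3=\frac1h\,\eta_h*\int_I\varsigma u\dd x_3\,,
\]
and (ii) follows. Finally, as $\int_I\sigma\dd x_3=0$, the left side of (iii) equals
\[
\frac1h\int_\Omega\eta_h(x'-z')\,\sigma(z_3):\big(R_{x'}'^T\nabla'y_h(z)-\Id_2\big)\dd z\,.
\]
We conclude by Lemma \ref{lem:point}(iii) and (i).
\end{proof}

\subsection{A calibration for creases}\label{sec:calibration}
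Let $f=(f_1,f_2,f_3)$ be a positively oriented orthonormal basis of $\R^3$. We write the points of $\mathbb S^2$ as $\nu=\cos\phi\,f_3+\sin\phi\,(\cos\alpha\,f_1+\sin\alpha\,f_2)$ with $\phi\in[0,\pi]$, and we define
\begin{equation}\label{eq:psi}
\psi_f(\nu):=\big(\phi\,f_2+\tfrac12\sin\alpha\,f_3\big)\wedge\nu,\qquad\omega_f(\nu):=\phi\;f_2\cdot\nu\,.
\end{equation}
The field $\psi_f$ is tangent to the sphere and smooth away from the poles $\pm f_3$. Since $|f_3\wedge\nu|=\sin\phi$ and $|\nabla\alpha|=1/\sin\phi$, both $\psi_f$ and $\omega_f$ are Lipschitz on $\mathbb S^2$.

\begin{lemma}\label{lem:sphere}
Let $\nu\ne\pm f_3$ and $(r_1|r_2|\nu)\in SO(3)$. Then
\[
r_j\cdot D\psi_f(\nu)r_i=\Sigma_{ij}+\omega_f(\nu)\,\epsilon_{ij}\qquad\text{for some }\Sigma\in\tfrac1{\sqrt2}\K.
\]
\end{lemma}

\begin{proof}
Both $\K$ and $\epsilon$ are invariant under rotations of the plane. So we may take $r_1=\partial_\phi\nu$ and $r_2=\partial_\alpha\nu/\sin\phi$. Then
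\[
f_2\wedge\nu=\cos\alpha\,r_1-\cos\phi\sin\alpha\,r_2,\qquad f_3\wedge\nu=\sin\phi\,r_2.
\]
Let $w:=\phi f_2+\frac12\sin\alpha f_3$. We have $r_j\cdot D\psi_f\,r_i=(Dw\,r_i\wedge\nu)\cdot r_j+\epsilon_{ij}\,w\cdot\nu$, where $w\cdot\nu=\omega_f+\frac12\cos\phi\sin\alpha$. This gives the stated formula with
\[
\Sigma=\begin{pmatrix}\cos\alpha&-\frac12\cos\phi\sin\alpha\\-\frac12\cos\phi\sin\alpha&\frac12\cos\alpha\end{pmatrix}.
\]
For symmetric $A$, the Cauchy--Schwarz inequality yields
\[
(\Sigma:A)^2\le(A_{11}+\tfrac12A_{22})^2+A_{12}^2=\tfrac12H(A)^2-\tfrac34A_{22}^2\,.\qedhere
\]
\end{proof}

It is essential that the skew part $\omega_f$ is Lipschitz, although $D\psi_f$ is discontinuous at the poles. This allows us to apply the calibration to frames that are only close to rotations.

\begin{proposition}[Calibration]\label{prop:cal}
There is a compactly supported Lipschitz map $\Phi^f\colon\R^{3\times3}\to\R^2$ with $\Phi^f(R)=R'^T\psi_f(Re_3)$ for $R\in SO(3)$ and with the following property. For all smooth $\R^3$-valued maps $m,b$ on an open subset of $\R^2$, the field $Q=(\nabla m\,|\,b)$ satisfies a.e.
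\[
|\Div\Phi^f(Q)|\le\tfrac1{\sqrt2}H(\nabla m^T\nabla b)+C_*\dist(Q,SO(3))\,|\nabla Q|\,.
\]
\end{proposition}

\begin{proof}
For a matrix $Q=(m_1|m_2|b)$ we set
\[
\hat b:=b/|b|,\qquad g_{jk}:=m_j\cdot m_k,\qquad\Theta:=g-\tfrac12(\tr g)\Id_2,\qquad s_k:=m_k\cdot b\,.
\]
The quantities $\Theta$ and $s$ vanish on $SO(3)$. Let $\chi$ be a smooth cut-off that equals $1$ where $\dist(Q,SO(3))\le\frac1{10}$ and $0$ where $\dist(Q,SO(3))\ge\frac15$. Summing over repeated indices in $\{1,2\}$, we define
\[
\Phi^f_j(Q):=\chi(Q)\Big[\psi_f(\hat b)\cdot m_j-\big(\psi_f(\hat b)\cdot m_k\big)\Theta_{jk}+\omega_f(\hat b)\,\epsilon_{jk}s_k\Big].
\]
Now let $m_j=\partial_jm$ and $B:=\nabla m^T\nabla b$. Where $\dist(Q,SO(3))\ge\frac1{10}$, the claim follows from the Lipschitz bound on $\Phi^f$. At the other points, choose $(r_1|r_2|\hat b)\in SO(3)$ within distance $C_*\dist(Q,SO(3))$ of $Q$. We write $\approx$ for equality up to $C_*\dist(Q,SO(3))|\nabla Q|$.

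We have the exact identities
\[
m_k\cdot\Delta m=\partial_j\Theta_{jk},\qquad B_{12}-B_{21}=-\epsilon_{jk}\partial_js_k\,.
\]
Since $\psi_f(\hat b)\perp\hat b$, the first one gives
\[
\psi_f(\hat b)\cdot\Delta m\approx\big(\psi_f(\hat b)\cdot m_k\big)\,m_k\cdot\Delta m\approx\partial_j\big[\big(\psi_f(\hat b)\cdot m_k\big)\Theta_{jk}\big].
\]
Since $\partial_j\hat b\approx B_{ij}r_i$, the second one and Lemma \ref{lem:sphere} give
\[
\partial_j[\psi_f(\hat b)]\cdot m_j\approx\Sigma:B+\omega_f(\hat b)(B_{12}-B_{21})\approx\Sigma:B-\partial_j\big[\omega_f(\hat b)\epsilon_{jk}s_k\big].
\]
On the set $\{\hat b=\pm f_3\}$ this holds a.e.\ with $\Sigma=0$, because there $\nabla\hat b=0$ and $\nabla[\psi_f(\hat b)]=0$ a.e., and $B\approx0$. Adding the two relations yields $\Div\Phi^f(Q)\approx\Sigma:B$, which proves the claim.
\end{proof}

\section{Compactness}\label{compactness}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
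By Proposition \ref{prop:avg}(ii),
\[
\int_{S_h}|\nabla Q_h|\le C\int_{S_h}a\le C,\qquad\int_{S_h}\dist^2(Q_h,SO(3))\le C\int_{S_h}\eps^2\le Ch\,.
\]
Hence a subsequence of $(Q_h)$ converges in $L^1_{\rm loc}(S)$ to some $R\in BV(S;SO(3))$. Parts (i) and (ii) of the proposition give $\fint_{B_h(x')\times I}|F-Q_h|^2\le C\eps(x')^2$. Integrating in $x'$, we find $F-Q_h\to0$ in $L^2_{\rm loc}(S\times\bar I)$. Thus $F\to R$ in measure. Since $\dist(F,SO(3))\to0$ in $L^2(\Omega)$, the convergence holds in $L^2(\Omega)$.

By the Poincar\'e inequality, a subsequence of $(y_h)$ converges in $W^{1,2}(\Omega)$ to a map $y$ with $\partial_3y=0$ and $\nabla'y=R'$. So $y\in\mathcal A$ and $Re_3=\nu$. Finally, $P_h\to\Id$ in $L^4(\Omega)$ by \eqref{eq:D}(i).
\end{proof}

For later use we note that this proof and Proposition \ref{prop:avg}(ii) also give
\begin{equation}\label{eq:convQ}
Q_h\to R\quad\text{and}\quad b_\varsigma\to\langle\varsigma\rangle\nu\quad\text{in }L^1_{\rm loc}(S).
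\end{equation}

\section{The $\Gamma$-liminf inequality}\label{liminf}

Let $(y_h,P_h)\overset{\tau}{\to}y$. We may assume that the energies converge to a finite limit. We may also assume that $\bar{\mathsf e}_h^0\L^2\rightharpoonup\mu_0$ and $h^{-1}\bar q_h\L^2\rightharpoonup\mu_1$ weakly$^*$ as measures in $S$. As $h^{1/4}\mathsf e_h\to0$ in $L^1$, the energy densities $\bar{\mathsf e}_h$ converge to $\mu_0+K\mu_1$. Therefore
\begin{equation}\label{eq:total}
(\mu_0+K\mu_1)(S)\le\lim_{h\to0}\E^h(y_h,P_h).
\end{equation}
Locally in $S$, we have $\eta_h*\bar{\mathsf e}^0_h\rightharpoonup\mu_0$, $\eps^2/h\rightharpoonup\mu_1$, and $a\rightharpoonup\L^2+\mu_0+K\mu_1$. We estimate the diffuse part and the creases separately.

\begin{lemma}\label{lem:diffuse}
As measures, $\mu_0+C_*\mu_1\ge\Psi(\II)\L^2+\frac{\sqrt2}4|\II^c|$.
\end{lemma}

\begin{proof}
Fix an odd measurable $\sigma\colon I\to\K$, and set $\Sigma:=\int_Ix_3\sigma\dd x_3$ and $\Gamma_\sigma:=\int_I\Psi_2^*(\sigma)\dd x_3\ge0$. Given $\delta>0$, choose $\chi\in C^1([0,\infty);[0,1])$ such that $|s\chi'(s)|\le\delta$, $\chi=0$ on $[\delta,\infty)$, and $\chi=1$ on $[0,\delta']$ for some $\delta'\in(0,\delta)$.

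For a rotation $O=(o_1|o_2|o_3)$, define $\xi_h\colon S_h\to\R^2$ and $X_h$ by
\[
(\xi_h)_j:=\sum_{i=1}^2o_i\cdot b_{\sigma_{ij}},\qquad X_h:=(Q_h-O,\ \xi_h).
\]
By Proposition \ref{prop:avg}(ii), $|\nabla X_h|\le Ca$. Since $|\xi_h|\le|X_h|$,
\[
\Div\big(\chi(|X_h|)\xi_h\big)\le\chi(|X_h|)\Div\xi_h+C\delta a\,.
\]
Where $\chi(|X_h|)\neq0$, we have $|O-R_{x'}|\le\delta+C_*\eps$. So replacing $o_i$ by $r_i$ in $\Div\xi_h$ produces an error of at most $C\delta a+C_*\eps^2/h$. Proposition \ref{prop:avg}(iii) now gives
\[
\Div\big(\chi(|X_h|)\xi_h\big)\le\eta_h*\bar{\mathsf e}_h^0+\Gamma_\sigma+C_*\frac{\eps^2}h+C\delta a+o(1).
\]
We have dropped the factor $\chi$ on the right, as all terms are nonnegative. By \eqref{eq:convQ}, $\xi_h\to\xi:=\Sigma\,O'^T\nu$ and $X_h\to X:=(R-O,\xi)$. Hence
\begin{equation}\label{eq:divlimit}
\Div\big(\chi(|X|)\xi\big)\le\mu_0+C_*\mu_1+\Gamma_\sigma\L^2+C\delta(\L^2+\mu_0+K\mu_1).
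\end{equation}

Restrict \eqref{eq:divlimit} to the Borel set $\{x'\in S\setminus S_R:|X(x')|<\delta'\}$. By the chain rule \cite[Theorem 3.96]{AFP}, the left side there equals $\Sigma:O'^T\tilde D\nu$, which is at least $\Sigma:\bII-C\delta|\tilde D\nu|$. Since $|X|\le C|R-O|$, finitely many such sets, for different $O$, cover $S\setminus S_R$. Moreover, $\bII$ does not charge $S_R$. Letting $\delta\to0$, we obtain
\[
\Sigma:\bII-\Gamma_\sigma\L^2\le\mu_0+C_*\mu_1\quad\text{in }S.
\]

We take the supremum of the densities over a countable $L^1$-dense family of odd functions $\sigma$. For the absolutely continuous part,
\[
\sup_\sigma\int_I\big(\sigma:x_3\II-\Psi_2^*(\sigma)\big)\dd x_3=\Psi(\II),
\]
because the optimal stress $\sigma=D\Psi_2(x_3\II)$ is odd. For the Cantor part, $\Sigma$ ranges over a dense subset of $\frac14\K$, which gives $\frac14H(\II^c)$. We conclude by \eqref{eq:rankone}.
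\end{proof}

\begin{lemma}\label{lem:crease}
As measures, $\mu_0+C_*\mu_1\ge\frac{\sqrt2}4\,\theta\,\H^1\llcorner J$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:avg}(iii) with $\sigma=\sgn(x_3)\sigma_0$ and maximize over $\sigma_0\in\K$. Then replace $R'_{x'}$ by $\nabla m$, using Proposition \ref{prop:avg}(ii). This gives
\[
\tfrac14H(\nabla m^T\nabla b)\le\eta_h*\bar{\mathsf e}_h^0+C+C_*\eps^2/h\,.
\]
Also, $\dist(Q_h,SO(3))|\nabla Q_h|\le C_*\eps^2/h$. By Proposition \ref{prop:cal} and \eqref{eq:convQ},
\[
\tfrac{\sqrt2}4\,|\Div\Phi^f(R)|\le\mu_0+C_*\mu_1+C\L^2
\]
for every basis $f$. Restricting to $J$, we get
\begin{equation}\label{eq:jump}
\tfrac{\sqrt2}4\,\big|\psi_f(\nu^+)\cdot\partial_ny^+-\psi_f(\nu^-)\cdot\partial_ny^-\big|\,\H^1\llcorner J\le\mu_0+C_*\mu_1\,.
\end{equation}

At a point of $J$, both $\nu^+$ and $\nu^-$ are orthogonal to $\partial_ty$. We can thus choose $f$ with $f_3=\nu^-$, $f_2=\pm\partial_ty$, and $\nu^+=\cos\theta\,f_3+\sin\theta\,f_1$. By \eqref{eq:psi}, $\psi_f(\nu^-)=0$ and $\psi_f(\nu^+)=\theta\,f_2\wedge\nu^+=\pm\theta\,\partial_ny^+$. This includes the case $\theta=\pi$. For this $f$, the modulus in \eqref{eq:jump} equals $\theta$. Since $\psi_f$ depends continuously on $f$, the claim follows by taking the supremum over a countable dense set of bases.
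\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Let $K_0\ge1$ be at least as large as the universal constants in Lemmas \ref{lem:diffuse} and \ref{lem:crease}. The two lower bounds in these lemmas are mutually singular. For $K\ge K_0$, their sum is therefore at most $\mu_0+K\mu_1$, and \eqref{eq:total} concludes the proof.
\end{proof}

\section{The $\Gamma$-limsup inequality}\label{limsup}

\subsection{Hinges and branch points}
A fold of angle $\theta$ has the profile $c_\theta(s):=(s\cos\frac\theta2,|s|\sin\frac\theta2)$. We first round it without stretching and without moving its two flanks.

\begin{lemma}\label{lem:hinge}
Let $\delta\in(0,1)$ and $\theta\in(0,\pi]$. There is a smooth unit-speed planar curve $\tilde c_\theta$ such that $\tilde c_\theta=c_\theta$ for $|s|\ge1$,
\[
\int_\R|\tilde c_\theta''|\dd s\le(1+\delta)\theta,\qquad\text{and}\qquad|\tilde c_\theta^{(k)}|\le C_{\delta,k}\,\theta\quad\text{for }k\ge2.
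\]
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth, odd, and nondecreasing, with $\chi_0=1$ on $[1,\infty)$. Let $\chi_1$ be smooth and odd, and let its restriction to $(0,\infty)$ be a bump of height $1$ and total variation $2$, supported in $(\frac12,1)$. For $\rho\in(0,\frac12)$ and $\lambda\in[0,\frac\delta2]$ set
\[
\vartheta(s):=\tfrac\theta2\big(\chi_0(s/\rho)+\lambda\chi_1(s)\big),\qquad\Delta(\lambda):=\int_0^1\cos\vartheta\dd s-\cos\tfrac\theta2\,.
\]
Then $\Delta(0)\ge0$. Since $|\vartheta|\le\frac{3\pi}4$, we also have $\Delta(\frac\delta2)\le\rho\theta^2-c\delta\theta^2$. With $\rho=c\delta$, there is thus $\lambda$ such that $\Delta(\lambda)=0$.

Let $\tilde c_\theta$ have the tangent $(\cos\vartheta,\sin\vartheta)$, and let $\tilde c_\theta(1)=c_\theta(1)$. Its first component is odd because $\Delta(\lambda)=0$, and its second component is even. Hence $\tilde c_\theta=c_\theta$ for $|s|\ge1$. The total variation of $\vartheta$ is $(1+2\lambda)\theta\le(1+\delta)\theta$.
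\end{proof}

Near a vertex of a crease pattern, the frame of the rounded surface may describe a noncontractible loop in $SO(3)$. In that case no immersion fills the vertex. We then use the branch map
\[
\beta(r\cos\phi,r\sin\phi):=(r\cos2\phi,\,r\sin2\phi,\,0).
\]
It is Lipschitz and flat, and it has the constant area factor $2$. Along a circle about the origin, $\nabla\beta$ generates the fundamental group $\mathbb Z_2$ of the space of injective $3\times2$ matrices, which is homotopy equivalent to $SO(3)$.

We use the relative Smale--Hirsch theorem \cite{Hirsch, EM} in the following form. \emph{Let $V\subset\R^2$ be open and let $A\subset V$ be a relatively closed, piecewise smooth set. Let $u$ be an immersion of a neighborhood of $A$ into $\R^3$. If $\nabla u$ agrees near $A$ with a continuous field of injective matrices on $V$, then $u$ agrees near $A$ with an immersion of $V$.}

\begin{lemma}\label{lem:branch}
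Let $m\colon\R^2\to\R^3$ be smooth, with $|\nabla^km|\le c_k$ for all $k\ge1$. Let $\mathcal G$ and $\mathcal B$ be disjoint finite families of closed squares of the unit grid, and assume $|\nabla m^T\nabla m-\Id_2|\le\frac12$ on the squares of $\mathcal G$. Then there is a Lipschitz map $\tilde m$ with the following properties.

{\rm(i)} $\tilde m=m$ on the squares of $\mathcal G$.

{\rm(ii)} $\tilde m$ is smooth except at the centers $z$ of some squares of $\mathcal B$. For these, $\tilde m-\beta(\cdot-z)$ is constant in the \emph{branch disc} $B_{1/8}(z)$.

{\rm(iii)} On the squares of $\mathcal G\cup\mathcal B$, outside the branch discs,
\[
\det(\nabla\tilde m^T\nabla\tilde m)\ge1/C,\qquad|\tilde m-m|+|\nabla\tilde m|+|\nabla^2\tilde m|+|\nabla^3\tilde m|\le C,
\]
where $C$ depends only on $(c_k)$.
\end{lemma}

\begin{proof}
Split the grid into four classes by the parity of the indices. We treat the squares of $\mathcal B$ class by class. Let $A$ be the union of the squares of $\mathcal G$ and of the squares already treated. We assume inductively that the current map $u$ satisfies the conclusion on $A$. We also assume that, outside the branch discs, its derivatives of every order are bounded in terms of $(c_k)$.

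Let $q\in\mathcal B$ belong to the next class. Let $z$ be its center, and let $V$ be the concentric open square of side $\frac32$. Within one class the sets $V$ are disjoint, and their closures avoid the earlier branch discs. Up to translations, $A\cap\bar V$ has finitely many possible shapes. For each shape, $u|_{\bar V}$ lies, up to a constant, in a fixed compact subset $\mathcal X$ of $C^\infty(\bar V)$ whose elements are immersions on $A\cap\bar V$.

Fix $u_0\in\mathcal X$. The field $\nabla u_0$ extends from a neighborhood of $A\cap V$ to a field of injective matrices on $V$, unless $\partial q\subset A$ and the loop $\nabla u_0|_{\partial q}$ is noncontractible. In that case we also prescribe $\beta(\cdot-z)$ near $\bar B_{1/8}(z)$, and the extension exists on $V\setminus\{z\}$. Apply the Smale--Hirsch theorem, and glue the result to $u_0$ with a cut-off in $C_c^\infty(V)$ that equals $1$ near $q$. We obtain a map $u_1$ that equals $u_0$ near $A\cap V$ and near $\partial V$. It is an immersion on $q$, apart from the possible branch point.

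If $u$ is sufficiently $C^1$-close to $u_0$, then $u_1+\chi(u-u_0)$ has the same properties relative to $u$, with uniform bounds. Here $\chi$ is smooth, vanishes on $B_{1/8}(z)$, and equals $1$ outside $B_{1/4}(z)$. Finitely many such neighborhoods cover $\mathcal X$. So all constants depend only on $(c_k)$, and the induction ends after four steps.
\end{proof}

\subsection{Approximation of the midsurface}
Let $\ell>0$. For a smooth map $m$ we set $g:=\nabla m^T\nabla m$ and
\[
\mathfrak s:=|g-\Id_2|+\ell|\nabla g|,\qquad\kappa:=|\nabla^2m|+\ell|\nabla^3m|\,.
\]
These quantities measure stretching and curvature. Where $m$ is an immersion, $\nu_m$ denotes its normal and $\II_m:=\nabla m^T\nabla\nu_m=-\nu_m\cdot\nabla^2m$. In a branch disc we have $\II_m=0$, and by convention we set $\mathfrak s:=1$ and $\kappa:=0$ there.

\begin{proposition}\label{prop:mid}
Let $y\in\mathcal A$ and $\delta\in(0,1)$. There is a constant $C_\delta=C(y,S,\delta)$ with the following property. For every $\gamma\in(0,1)$ and all sufficiently small $\ell$ there is a Lipschitz map $m=m_\ell\colon S\to\R^3$ which is a smooth immersion except at the centers of finitely many branch discs of radius $\ell/8$, and which satisfies
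\begin{align*}
&{\rm(i)}\quad\det g\ge1/C_\delta,\qquad|\nabla m|+\ell\kappa+\ell^{-1}|m-y|\le C_\delta\,,\\
&{\rm(ii)}\quad\int_S\mathfrak s\dd x'\le\gamma\ell,\qquad\int_S\kappa\dd x'\le C_\delta\,,\\
&{\rm(iii)}\quad\int_SH(\II_m-\II)\dd x'\le\sqrt2\,|\II^c|(S)+\sqrt2\,(1+\delta)\int_J\theta\dd\H^1+\gamma\,.
\end{align*}
Moreover, $\nabla m_\ell\to\nabla y$ in measure as $\ell\to0$.
\end{proposition}

\begin{proof}
Let $\gamma'\in(0,1)$, to be fixed at the end. The constants $C$ and $C_\delta$ may depend on $y$ but not on $\gamma'$, and $o(1)$ refers to $\ell\to0$.

\emph{Step 1: Extension and mollification.} We extend $y$ to a Lipschitz map on $\R^2$ such that $\Lambda:=|D\nabla y|$ is finite and $\Lambda(\partial S)=0$. To this end, let $(\varphi_j)$ be a smooth locally finite partition of unity in $S$, and let $w:=\sum_j\varphi_j(\eta_{\rho_j}*y-y)$. If the radii $\rho_j$ are small enough, then $w$ is Lipschitz on $\R^2$, the measure $D\nabla w$ is finite and concentrated in $S$, and $y+w\in W^{2,1}\cap W^{1,\infty}(S)$. Extend $y+w$ by Stein's operator \cite[Chapter VI]{Stein}, which is bounded on both spaces, and subtract $w$.

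Let $m^0:=\eta_\ell*y$ and $\varrho(x'):=\min\{1,\ell^{-1}\Lambda(B_{10\ell}(x'))\}$. Let $A$ be the mean of $\nabla y$ on $B_{10\ell}(x')$. The Sobolev--Poincar\'e inequality in two dimensions gives
\[
\fint_{B_{10\ell}(x')}|\nabla y-A|^2\le C\varrho(x')^2 .
\]
Hence $\ell^{k-1}|\nabla^km^0|\le C_k\varrho$ for $k\ge2$. In particular, $\int_{\R^2}\kappa\le C$ for $m^0$.

Let $S^+$ be the $3\ell$-neighborhood of $S$, and let $S^\partial$ be the set of points of $S^+$ within distance $10\ell$ of $\partial S$. For $x'\in S^\partial$, a fixed fraction of $B_{10\ell}(x')$ lies in $S$. So $A$ is within $C\varrho$ of an isometric matrix. As $\Lambda(\partial S)=0$, it follows that
\begin{equation}\label{eq:bdry}
\int_{S^\partial}\big(\ell^{-1}\mathfrak s+\kappa\big)\dd x'\le\frac C\ell\int_{S^\partial}\varrho\dd x'=o(1).
\end{equation}
In $S^+\setminus S^\partial$, the isometry constraint gives
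\[
g-\Id_2=(\eta_\ell*\nabla y)^T(\eta_\ell*\nabla y)-\eta_\ell*(\nabla y^T\nabla y).
\]
The right side does not change if $\nabla y$ is replaced by $\nabla y-A$. Therefore
\begin{equation}\label{eq:comm}
\mathfrak s\le C\varrho^2\quad\text{in }S^+\setminus S^\partial .
\end{equation}

\emph{Step 2: Inserting hinges.} For $\H^1$-a.e.\ $z\in J$, the blow-ups $\ell^{-1}(y(z+\ell x')-y(z))$ converge in $W^{1,1}_{\rm loc}$ to the straight fold
\[
y_z(x')=(x'\cdot t)\,\partial_ty(z)+O_z\,c_{\theta(z)}(x'\cdot n).
\]
Here $O_z$ is a linear isometry of $\R^2$ onto $\partial_ty(z)^\perp$. By rectifiability and the theorems of Lusin and Egorov, there is a compact set $\Gamma\subset J$ with $\Lambda(J\setminus\Gamma)\le\gamma'$ that lies in finitely many disjoint compact $C^1$ arcs in $S$. We may require that on $\Gamma$ the angle $\theta$ is continuous, $n$ is normal to the arcs, and the blow-ups converge uniformly. Fix $T\ge100$ with $\H^1(\Gamma)/T\le\gamma'$.

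Divide the arcs into subarcs of length $T\ell$, discarding one remainder per arc. In each subarc that meets $\Gamma$, choose a point $z_k\in\Gamma$. If $N$ is the number of these points, then
\[
NT\ell\to\H^1(\Gamma),\qquad\sum_k\theta(z_k)\,T\ell\to\int_\Gamma\theta\dd\H^1 .
\]
Let $Z_k$ be the rectangle defined by two conditions: $|(x'-z_k)\cdot n(z_k)|\le12\ell$, and $x'\cdot t(z_k)$ lies in the projection of the subarc, shortened by $\ell$ at both ends. For small $\ell$, the rectangles are disjoint and lie in $S\setminus S^\partial$. Their union $Z$ has area $O(\ell)$. The set $\Gamma_\ell:=\{z\in\Gamma:B_{10\ell}(z)\subset Z\}$ satisfies $\H^1(\Gamma\setminus\Gamma_\ell)\le CN\ell+o(1)$. Since the jump of $\nabla y$ is bounded,
\begin{equation}\label{eq:rest}
\Lambda(J\setminus\Gamma_\ell)\le C\gamma'+o(1).
\end{equation}

Let $\tilde y_z$ be defined like $y_z$, with $\tilde c_\theta$ in place of $c_\theta$. It is a smooth isometry. The difference $\tilde y_z-\eta*y_z$ vanishes for $|x'\cdot n|\ge1$, and its derivatives of order $k$ are bounded by $C_{\delta,k}$. We define $m:=m^0$ outside $Z$, and
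\[
m:=m^0+\ell\,\chi_k\,\big(\tilde y_{z_k}-\eta*y_{z_k}\big)\Big(\frac{\cdot-z_k}\ell\Big)\quad\text{in }Z_k\,.
\]
Here $\chi_k$ is a cut-off on the scale $\ell$ in the direction $t(z_k)$. It vanishes near the short sides of $Z_k$ and equals $1$ at distance at least $\ell$ from them. The map $m$ is smooth, and $\ell^{k-1}|\nabla^km|\le C_{\delta,k}$ on $\R^2$ for $k\ge1$.

\emph{Step 3: Estimates.} The parts of the rectangles where $\chi_k\ne1$ have total area at most $CN\ell^2\le(C\gamma'+o(1))\ell$. There $\mathfrak s+\ell\kappa\le C_\delta$. In the remaining part $Z^\circ$ of $Z$, the rescaled map $m$ is $o(1)$-close in $C^3$ to $\tilde y_{z_k}$, up to a constant and uniformly in $k$. By Lemma \ref{lem:hinge},
\begin{equation}\label{eq:inside}
\begin{gathered}
\int_{Z^\circ}\mathfrak s=o(\ell),\qquad\int_{Z^\circ}\kappa\le C_\delta\int_\Gamma\theta\dd\H^1+o(1),\\
\int_{Z^\circ}H(\II_m-\II)\le\sqrt2\,(1+\delta)\int_\Gamma\theta\dd\H^1+o(1).
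\end{gathered}
\end{equation}

Next consider $S^\circ:=S\setminus(Z\cup S^\partial)$. The $10\ell$-discs about its points do not meet $\Gamma_\ell$. By \eqref{eq:comm} and Fubini's theorem,
\[
\frac1\ell\int_{S^\circ}\mathfrak s\dd x'\le C\int_{S\setminus\Gamma_\ell}\min\{1,\ell^{-1}\Lambda(B_{20\ell}(z))\}\dd\Lambda(z).
\]
The set where $\Lambda$ has positive upper one-dimensional density is $\sigma$-finite for $\H^1$. It is thus negligible for the diffuse part of $\Lambda$ \cite[Proposition 3.92]{AFP}. By dominated convergence and \eqref{eq:rest},
\begin{equation}\label{eq:outside}
\ell^{-1}\int_{S^\circ}\mathfrak s\dd x'\le C\gamma'+o(1).
\end{equation}

At points of $S^\circ$ where $|g-\Id_2|\le\frac12$, formula \eqref{eq:gauss} yields
\[
|\II_m-\eta_\ell*\bII|(x')\le\int\eta_\ell(x'-z)\,|\nu_m(x')-\nu(z)|\dd|\bII|(z)+\big(\eta_\ell*|D^j\nabla y|\big)(x').
\]
Now $|\bII|$-a.e.\ $z$ is a Lebesgue point of $\nabla y$. At such a point, $\sup_{B_\ell(z)}|\nabla m^0-\nabla y(z)|\to0$. So the integral of the first term on the right tends to zero. The integral of the second term over $S^\circ$ is bounded by \eqref{eq:rest}. Furthermore, $\eta_\ell*\II\to\II$ in $L^1$, and $\int H(\eta_\ell*\II^c)\le\sqrt2|\II^c|(S)$ by convexity and \eqref{eq:rankone}.

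Combining this with \eqref{eq:bdry}, \eqref{eq:inside}, and \eqref{eq:outside}, we obtain for small $\ell$
\begin{equation}\label{eq:summary}
\begin{gathered}
\int_{S^+}\mathfrak s\le C_\delta\gamma'\ell,\qquad\int_{S^+}\kappa\le C_\delta,\\
\int_{S\cap\{|g-\Id_2|\le1/2\}}H(\II_m-\II)\le\sqrt2\,|\II^c|(S)+\sqrt2\,(1+\delta)\int_J\theta\dd\H^1+C_\delta\gamma'.
\end{gathered}
\end{equation}

\emph{Step 4: Removing degenerate points.} Consider the squares of a grid of side $\ell$ that meet $S$. Call such a square bad if $|g-\Id_2|>\frac12$ at one of its points, and good otherwise. Since $\ell|\nabla g|\le C_\delta$, each bad square meets a disc of radius $\ell/C_\delta$ in $S^+$ on which $\mathfrak s\ge\frac14$. By \eqref{eq:summary}, the bad squares have total area at most $C_\delta\gamma'\ell$.

Apply Lemma \ref{lem:branch} on the scale $\ell$, and call the new map $m$ again. It satisfies (i). It is unchanged on the good squares, and $\mathfrak s+\ell\kappa\le C_\delta$ on the bad ones. The bad squares therefore contribute at most $C_\delta\gamma'+o(1)$ to the integrals of $\ell^{-1}\mathfrak s$, $\kappa$, and $H(\II_m-\II)$. Choosing $\gamma'$ small in terms of $\gamma$ and $C_\delta$ gives (ii) and (iii). Finally, $m=m^0$ outside a set of area $O(\ell)$, so $\nabla m\to\nabla y$ in measure.
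\end{proof}

\subsection{Recovery sequences}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(ii)}]
Let $y\in\mathcal A$ and $\delta\in(0,1)$. The minimizer in the definition of $\Psi_2(x_3\II)$ is a bounded measurable function on $\Omega$. By density, there are $A\in C^\infty(\bar\Omega;\R^{2\times2}_{\rm sym})$ and $w\in C^\infty(\bar\Omega;\R^3)$ with
\begin{equation}\label{eq:Aw}
\int_\Omega\tfrac12\Q_3\big(\iota(A)+R^T\partial_3w\otimes e_3\big)+H(x_3\II-A)\dd x\le\int_S\Psi(\II)\dd x'+\delta\,.
\end{equation}
Let $M$ be large in terms of $C_\delta$, and let $\gamma\in(0,1)$. Take $m$ from Proposition \ref{prop:mid} with $\ell:=Mh$. Note that $h\kappa\le C_\delta/M$.

\emph{Step 1: Volume-preserving thickening.} Let
\[
j(x',s):=\det(\nabla m+s\nabla\nu_m\,|\,\nu_m)=\sqrt{\det g}\,\det(\Id_2+s\,g^{-1}\II_m).
\]
For large $M$, the equation $\int_0^\zeta j(x',s)\dd s=hx_3$ defines a function $\zeta$ on $\Omega$ with $|\zeta|\le C_\delta h$ and $j(x',\zeta)\ge1/C_\delta$. Put
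\[
y_h^0:=m+\zeta\,\nu_m\,.
\]
Then $\det\nabla_hy_h^0=j\,\partial_3\zeta/h=1$. Over a branch disc, $\nu_m=e_3$ and $\zeta=hx_3/2$. Elsewhere, the defining equation and its derivative give
\[
|\zeta-hx_3|\le C_\delta h(\mathfrak s+h\kappa),\qquad|\nabla'\zeta|\le C_\delta(\mathfrak s+h\kappa)/M\,.
\]
In particular, $y_h^0$ is Lipschitz and $|\nabla_hy_h^0|\le C_\delta$.

Write the polar decomposition as $\nabla_hy_h^0=O_h\exp\Xi_h$, with $O_h\in SO(3)$ and $\Xi_h\in\R^{3\times3}_{\dev}$. We have $|\Xi_h|\le C_\delta$. Outside the branch discs, the upper $2\times2$ block of $(\nabla_hy_h^0)^T\nabla_hy^0_h$ is
\[
g+2\zeta\,\II_m+\zeta^2\nabla\nu_m^T\nabla\nu_m+\nabla'\zeta\otimes\nabla'\zeta.
\]
Its off-diagonal block is $h^{-1}\partial_3\zeta\,\nabla'\zeta$, and its last entry is $1+O(\mathfrak s+h\kappa)$. Expanding the logarithm and using $\tr\Xi_h=0$ for the last entry, we find
\begin{equation}\label{eq:Xi}
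|\Xi_h-hx_3\,\iota(\II_m)|\le C_\delta\Big(\mathfrak s+\frac{h\kappa}M\Big).
\end{equation}
Over the branch discs this holds trivially, since $\mathfrak s=1$. By Proposition \ref{prop:mid}(ii),
\begin{equation}\label{eq:Xi2}
\frac1h\int_\Omega|\Xi_h-hx_3\,\iota(\II_m)|+|\Xi_h|^2\dd x\le C_\delta\Big(M\gamma+\frac1M\Big).
\end{equation}
In particular, $\Xi_h\to0$ and $O_h\to R$ in measure as $h\to0$.

\emph{Step 2: The energy.} We define
\[
y_h:=y_h^0+h^2w,\qquad P_h:=\exp\big(\Xi_h-h\,\iota(A)\big)\in SL(3).
\]
Then $y_h\to y$ uniformly, and $\det\nabla_hy_h=1+O(h)$. Moreover, $\nabla_hy_hP_h^{-1}=O_h(\Id+hG_h)$ with
\[
G_h=\frac{\exp(\Xi_h)\exp(h\,\iota(A)-\Xi_h)-\Id}h+O_h^T\,(h\nabla'w\,|\,\partial_3w)\,P_h^{-1}.
\]
The fields $G_h$ are uniformly bounded, and they converge in measure to $\iota(A)+R^T\partial_3w\otimes e_3$. By \eqref{eq:W} and dominated convergence,
\[
\frac1{h^2}\int_\Omega W(\nabla_hy_hP_h^{-1})\dd x\to\int_\Omega\tfrac12\Q_3\big(\iota(A)+R^T\partial_3w\otimes e_3\big)\dd x\,.
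\]
By \eqref{eq:D}(ii), \eqref{eq:Xi2}, and $\int_I|x_3|\dd x_3=\frac14$,
\[
\frac1h\int_\Omega\D(P_h)\le\int_\Omega H(x_3\II-A)+\frac14\int_SH(\II_m-\II)+C_\delta\Big(M\gamma+\frac1M\Big)+o(1).
\]
Together with \eqref{eq:Aw} and Proposition \ref{prop:mid}(iii), this gives
\[
\limsup_{h\to0}\E^h(y_h,P_h)\le(1+\delta)\,\E^0(y)+\delta+\gamma+C_\delta\Big(M\gamma+\frac1M\Big).
\]
The constant $C_\delta$ does not depend on $M$ or $\gamma$. We let $\gamma\to0$, then $M\to\infty$, then $\delta\to0$, and we select a diagonal sequence that converges uniformly to $y$. By Theorem \ref{thm:comp}, it converges in the sense of $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:confinement}]
As a $\Gamma$-limit, $\E^0$ is lower semicontinuous in $L^1$. It satisfies $\E^0(y)\ge c|D\nabla y|(S)-C$. Let $z(s):=\dist(s,r\mathbb Z)$. The map $(z(x_1),z(x_2),0)$ belongs to $\mathcal A$ and takes values in the ball of radius $r$. For small $r$, its creases have total length at most $C/r$. So the minimum exists, and $\mathfrak m(r)\le C/r$ for small $r$.

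For the lower bound, fix $\varphi\in C_c^\infty(S)$ with $\int\varphi=1$. If $y\in\mathcal A$ and $\|y\|_\infty\le r$, then
\[
2=\int_S\varphi|\nabla y|^2=-\int_S\varphi\,y\cdot\mathrm d\Delta y-\int_Sy\cdot\nabla y\,\nabla\varphi\le Cr\big(|D\nabla y|(S)+1\big).
\]
Hence $\mathfrak m(r)\ge c/r$ for small $r$.

Let $\mathfrak m_h(r)$ be the infimum of $\E^h$ in the statement. Theorems \ref{thm:comp} and \ref{thm:main} and the uniform convergence of recovery sequences give
\[
\mathfrak m(r)\le\liminf_{h\to0}\mathfrak m_h(r)\le\limsup_{h\to0}\mathfrak m_h(r)\le\mathfrak m(r')\qquad\text{for all }0<r'<r.
\]
The monotone function $\mathfrak m$ is continuous outside a countable set, which concludes the proof.
\end{proof}

\end{document}
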